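\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title[Control of the harmonic heat equation from cones]{Control of the harmonic heat equation: conical control regions and a critical right angle}
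\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the null-controllability of the equation $(\partial_t-\Delta+|x|^2)f=\mathbf 1_\omega u$ when $\omega$ is an open cone. In the plane, it holds in some time if and only if the widest sector missed by $\omega$ has angle $\theta<\pi/2$. As $\theta\to\pi/2$, the minimal time is equivalent to $G/(\pi-2\theta)$, where $G$ is Catalan's constant. In every dimension $d\geq2$, a round cone is a control region if and only if its half-aperture exceeds $3\pi/4$. The main tool is a reformulation of null-controllability as a splitting estimate for complex polynomials.
\end{abstract}
\maketitle

\section{Setting}

Let $d\geq 2$, let $H=-\Delta+|x|^2$ be the harmonic oscillator on $L^2(\R^d)$, and let $\omega\subset\R^d$ be measurable. The controlled harmonic heat equation is
\begin{equation}\label{eq:main}
\left\{\begin{array}{ll}
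(\partial_t+H)f(t,x)=\mathbf 1_\omega u(t,x) & t\in(0,T),\ x\in\R^d,\\
f(0,x)=f_0(x) & x\in\R^d.
\end{array}\right.
\end{equation}
We call it \emph{null-controllable on $\omega$ in time $T$} if every $f_0\in L^2(\R^d)$ can be steered to $f(T)=0$ by some $u\in L^2((0,T)\times\omega)$. The infimum of these times is the \emph{minimal time} $T^*(\omega)\in[0,+\infty]$. By duality \cite[Theorem 2.44]{coron}, null-controllability in time $T$ amounts to the observability inequality
\begin{equation}\label{eq:obs}
\|f(T)\|\leq C\|f\|_{L^2((0,T)\times\omega)}\qquad\text{for all }f(t)=e^{-tH}f_0,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\R^d)$.

The \emph{cone over} $\Omega\subset\Sph^{d-1}$ is $\{x\neq0: x/|x|\in\Omega\}$. A \emph{wedge} and a \emph{round cone} of half-aperture $\alpha$ are the images under an orthogonal map of, respectively,
\[
W_\alpha=\{x\in\R^d:|x_2|<x_1\tan\alpha\}\qquad\text{and}\qquad\{x\in\R^d:x_1>|x|\cos\alpha\}.
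\]
In the plane, both are sectors of angle $2\alpha$.

\section{Bibliographical comments}

Without the potential, the heat equation on $\R^d$ is null-controllable exactly on thick sets \cite{EV,WWZZ}, so the control region cannot miss arbitrarily large balls. A confining potential relaxes this condition. Miller \cite{miller} proved that with the potential $|x|^{2k}$, $k\geq2$, null-controllability holds in any time on any non-empty open cone. The harmonic case $k=1$ is critical for his argument. On a cone, the spectral inequality for eigenvalues below $\lambda$ costs $e^{C\lambda}$. This is of the same order as the dissipation, and the iteration of Lebeau and Robbiano \cite{LR} does not converge. In fact, Miller and Duyckaerts--Miller \cite{miller,DM} showed that \eqref{eq:main} is never null-controllable on a half-space. This leaves the question of which cones control the harmonic heat equation.

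Later positive results for \eqref{eq:main} treat equidistributed unions of balls \cite{BPS}, thick sets \cite{BJPS}, sets that are thick at the scale $\langle x\rangle^{s}$ with $s<1$ \cite{MPS}, and sets of decaying density \cite{DSV}. They hold in arbitrarily small time, and they all require $\operatorname{dist}(x,\omega)=o(|x|)$. To our knowledge, null-controllability was not known, in any time, on any set that misses an open cone, however narrow.

Our method comes from the work of Duprez and Koenig on the Grushin equation \cite{DK}. Following \cite{koenig}, they turn the observability inequality into an estimate on complex polynomials, which they refute by function theory. For their positive result, they join a solution controlled from the left and a solution controlled from the right with a cutoff. We adapt both ideas.

We also borrow from the theory of reachable states. For the heat equation on a half-line, these states are holomorphic on a quarter-plane \cite{AHS}. See \cite{HO2} for the one-dimensional harmonic oscillator, and \cite{SW} for the use of complex contours in higher dimension. Hartmann and Orsoni \cite{HO1} used H\"ormander's $\bar\partial$ estimate to split such states between the two ends of an interval.

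Finally, a right angle appears in the backward uniqueness problem for the heat equation. In a narrower cone, Escauriaza found a non-zero bounded solution that vanishes at the final time, see \cite{LS}. This is a statement about one initial state, whereas we have to control all of them.

\section{Main results}

Let $G=\int_0^1s^{-1}\arctan s\dd s=0.9159\ldots$ be Catalan's constant. Below, $o(1)$ is a quantity that depends only on $\alpha$ and $d$ and tends to $0$ as $\alpha\to\pi/4$.

\begin{theorem}[Positive result]\label{th:pos}
Let $0<\alpha<\pi/4$, and assume one of the following:
\begin{enumerate}
\item $\omega$ is the cone over an open set $\Omega\subset\Sph^{d-1}$, and each connected component of $\Sph^{d-1}\setminus\Omega$ lies in some wedge of half-aperture $\alpha$;
\item $\R^d\setminus\omega$ lies in a translate of a wedge of half-aperture $\alpha$.
\end{enumerate}
Then $T^*(\omega)$ is finite, and
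\[
T^*(\omega)\leq\frac{G+o(1)}{\pi-4\alpha}.
\]
\end{theorem}

The proof is in Section~\ref{sec:pos}. The next result, proved in Section~\ref{sec:neg}, shows that the angle and the constant are both optimal.

\begin{theorem}[Negative result]\label{th:neg}
Assume that \eqref{eq:main} is null-controllable on $\omega$ in time $T$.
\begin{enumerate}
\item If $\omega$ misses a round cone of half-aperture $\alpha$, then $\alpha<\pi/4$ and $\tanh T\geq\tan\alpha$.
\item If $\omega$ misses a wedge of half-aperture $\alpha<\pi/4$, then
\[
T\geq\frac{G-o(1)}{\pi-4\alpha}.
\]
\end{enumerate}
\end{theorem}

The two theorems decide the question for all open planar cones and for all round cones.

\begin{corollary}\label{cor:plane}
Let $d=2$, let $\omega$ be the cone over a non-empty open set $\Omega\subsetneq\Sph^1$, and let $2\alpha$ be the largest length of an arc of $\Sph^1\setminus\Omega$. Then \eqref{eq:main} is null-controllable on $\omega$ in some time if and only if $2\alpha<\pi/2$. Moreover, $(\pi-4\alpha)T^*(\omega)\to G$ as $\alpha\uparrow\pi/4$, uniformly in $\Omega$.
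\end{corollary}

\begin{corollary}\label{cor:round}
Let $d\geq2$, $r_0\geq0$, $0<\phi<\pi$ and $\omega=\{|x|>r_0,\ x_1>|x|\cos\phi\}$. If $\phi>3\pi/4$, then $0<T^*(\omega)<+\infty$. Otherwise $T^*(\omega)=+\infty$.
\end{corollary}

Both corollaries are derived in Section~\ref{sec:cor}.

\section{Comments and open problems}

We first describe where the right angle comes from. When $d=2$, each polynomial $p$ of one variable gives a solution $e^{-2t-|x|^2/2}p(e^{-2t}(x_1+ix_2))$. On a cone, \eqref{eq:obs} therefore implies
\[
\int_\C|p(z)|^2e^{-e^{4T}|z|^2}\leq C\int_\omega|p(z)|^2e^{-|z|^2}.
\]
This is the direct analogue of the estimate in \cite{DK}. It involves too few solutions to give a sufficient condition, so we use polynomials of $d$ complex variables and write the estimate in dual form.

Let $\nu_\pm$ be the inner unit normals to the two faces of $W_\alpha$, and let
\begin{equation}\label{eq:K}
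\cK_\pm=\{\zeta\in\C^d:\sqrt2\,\Re\zeta\cdot\nu_\pm\geq|\zeta|\}.
\end{equation}
Null-controllability outside $W_\alpha$ forces every polynomial to be the sum of two holomorphic functions of Gaussian growth, one bounded on $\cK_+$ and the other on $\cK_-$ (Lemma~\ref{lem:split}). Conversely, a slightly stronger splitting produces controls. The cones $\cK_\pm$ meet only at the origin exactly when $\alpha<\pi/4$, and the cost of the splitting determines the minimal time to leading order. Testing \eqref{eq:obs} on the heat kernel, as in Theorem~\ref{th:neg}(i), finds the right angle but only gives a logarithmic blow-up.

Some questions remain open. We do not compute $T^*(\omega)$ for a fixed angle. When $d\geq3$, some cones are covered by neither theorem, for instance the complement of a closed octant in $\R^3$. In these dimensions our two bounds for round cones also blow up at different rates. Lastly, we do not know whether a ball around the vertex can always be removed from $\omega$ in Theorem~\ref{th:pos}(i).

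\section{Proof of the positive result}\label{sec:pos}

For each eigenfunction of $H$, we construct a solution of the backward equation in a wedge that starts from this eigenfunction and decays. We then cut these solutions off inside $\omega$.

\subsection{Notation and two lemmas}

Set
\[
\eps=\pi/4-\alpha,\qquad\nu_\pm=(\sin\alpha,\pm\cos\alpha,0,\dots,0),
\]
so that $W:=W_\alpha=\{x\cdot\nu_+>0,\ x\cdot\nu_->0\}$. The dot product is bilinear on $\C^d$, and $\zeta^2=\zeta\cdot\zeta$.

By Mehler's formula, $e^{|x|^2/2}e^{-tH}f_0$ extends for $t>0$ to the entire function $\zeta\mapsto\int M_t(x,\zeta)f_0(x)\dd x$, where, with $q=e^{-2t}$,
\begin{equation}\label{eq:mehler}
M_t(x,\zeta)=\Big(\frac{q}{\pi(1-q^2)}\Big)^{d/2}\exp\Big(-\frac{(1+q^2)|x|^2-4q\,x\cdot\zeta+2q^2\zeta^2}{2(1-q^2)}\Big).
\end{equation}
The numerator in the exponent has real part at least $|x-2q\Re\zeta|^2-2q^2|\zeta|^2$. Hence
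\begin{equation}\label{eq:Mbound}
\|M_t(\cdot,\zeta)\|\leq Ce^{|\zeta|^2}\qquad(t\geq1,\ \zeta\in\C^d).
\end{equation}

On $\C^2$ we use complex polar coordinates:
\[
\zeta=r(\cos\vartheta,\sin\vartheta),\quad\rho=\arg r,\quad\vartheta=\sigma+i\beta,\quad a=\arctan(\tanh\beta).
\]
Note that $\pi/4\pm a=\arctan e^{\pm2\beta}$. We have $|\zeta|^2=|r|^2\cosh2\beta$ and $(\cosh\beta,\sinh\beta)=\sqrt{\cosh2\beta}\,(\cos a,\sin a)$. Expanding $\zeta\cdot\nu_+=r\cos(\vartheta-\pi/4-\eps)$ then gives
\begin{equation}\label{eq:polar}
\frac{\sqrt2\,\Re\zeta\cdot\nu_+}{|\zeta|}=\cos(\rho+a)\cos(\sigma-\eps)+\cos(\rho-a)\sin(\sigma-\eps).
\end{equation}

In the rest of this section and in the appendices, $\eta\in(0,1)$ is fixed and $\eps$ is small enough in terms of $\eta$ and $d$. We put
\[
\delta=\eps^4,\qquad N=d+10,\qquad L=\exp\frac{G/2+2\eta}{\eps},\qquad T_1=\frac{G+6\eta}{4\eps}.
\]
We will show that $T^*(\omega)\leq T_1$. This proves Theorem~\ref{th:pos}, because its hypotheses persist when $\alpha$ increases and $\eta$ is arbitrary. Constants $c,C$ depend only on $d$ and $\eta$. Constants $C_*$ may depend on all the fixed parameters, including $\eps$, but not on the degree $n$ or on the solution.

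Consider the sets
\[
\cD_\pm=\{\zeta\in\C^d:|\Im\zeta|<\Re\zeta\cdot\nu_\pm\},\qquad
\cS_\pm=\{\zeta\in\cD_\pm:\sqrt2\,\Re\zeta\cdot\nu_\pm>(1-\delta)|\zeta|\}.
\]
They are open convex cones, and they contain the ball of center $\nu_\pm$ and radius $1/10$. The first lemma, proved in Appendix~\ref{app:half}, solves the heat equation backward in a half-space.

\begin{lemma}\label{lem:half}
Let $g$ be holomorphic on $\cD_\pm$, with $|g|\leq(1+|\zeta|)^{-N}$ on $\cS_\pm$ and $|g|\leq e^{\delta^3|\zeta|^2}$ on $\cD_\pm$. There is a smooth solution of $(\partial_\tau+\Delta)w=0$ on $\{\tau>0,\ x\cdot\nu_\pm>0\}$ with the following properties. For $x\cdot\nu_\pm\geq1$ and $|\mu|\leq6$, we have $\partial_x^\mu w(\tau,x)\to\partial^\mu g(x+\nu_\pm)$ as $\tau\to0$, and
\begin{equation}\label{eq:half}
|\partial_x^\mu w(\tau,x)|\leq C_*(1+\tau)^{-N/2}\exp\frac{(1-\delta/3)|x|^2}{2(1+4\tau)}.
\end{equation}
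\end{lemma}

The second lemma, proved in Appendix~\ref{app:cutoff}, provides a holomorphic cutoff between $\cS_+$ and $\cS_-$.

\begin{lemma}\label{lem:cutoff}
Let $d=2$ and $n\geq1$. There are holomorphic functions $\chi_\pm$ on $\cD_+\cup\cD_-$ such that $\chi_++\chi_-=1$ and
\begin{align}
|\chi_\pm(\zeta)|&\leq C_*(CL)^n(1+|\zeta|)^2\Big(1+\frac{\eps^7|\zeta|}{\sqrt n}\Big)^{-n}&&\text{on }\nu_\pm+\cS_\pm,\label{eq:chi1}\\
|\chi_\pm(\zeta)|&\leq C_*(CL)^ne^{\eps^{13}|\zeta|^2}&&\text{on }\nu_\pm+\cD_\pm.\label{eq:chi2}
\end{align}
\end{lemma}

\subsection{Backward solutions in a wedge}

\begin{prop}\label{prop:wedge}
Let $R>0$, and let $H\varphi=(2n+d)\varphi$ with $\|\varphi\|=1$. There is a smooth solution of $(\partial_t-H)v=0$ on $\{t>0,\ e^{2t}x\in W-Re_1\}$ such that, for $|\mu|\leq6$, $\partial_x^\mu v\to\partial^\mu\varphi$ pointwise as $t\to0$, and
\begin{equation}\label{eq:v}
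|\partial_x^\mu v(t,x)|\leq C_*e^{2nT_1}e^{-10t-\delta|x|^2/10}.
\end{equation}
\end{prop}

\begin{proof}
Write $\varphi=Pe^{-|x|^2/2}$, where $P$ is a polynomial of degree $n$. By \eqref{eq:Mbound} with $t=1$, we have $|P|\leq C^{n+1}$ on the complex ball of radius $\sqrt{n+1}$. The maximum principle outside a disk, applied on complex lines through $0$, gives
\[
|P(\zeta)|\leq C^{n+1}\big(1+|\zeta|/\sqrt{n+1}\big)^n\qquad(\zeta\in\C^d).
\]
Let $R'=R+3/\sin\alpha$ and $n'=n+N+2$. Since $(1+s/\sqrt{n+1})^n\leq e^{n+s^2}$ for $s\geq0$,
\begin{equation}\label{eq:P}
|P(\zeta-R'e_1)|\leq C_*(C\eps^{-7})^n\Big(1+\frac{\eps^7|\zeta|}{2\sqrt{n'}}\Big)^n\leq C_*(C\eps^{-7})^ne^{\eps^{14}|\zeta|^2}.
\end{equation}

Take $\chi_\pm$ from Lemma~\ref{lem:cutoff} with index $n'$, and set
\[
g_\pm(\zeta)=P(\zeta-R'e_1)\,\chi_\pm(\zeta_1,\zeta_2).
\]
The projection $\zeta\mapsto(\zeta_1,\zeta_2)$ maps $\cD_\pm$ and $\cS_\pm$ into their two-dimensional versions, and $|\zeta|\leq2|(\zeta_1,\zeta_2)|$ on $\cS_\pm$. By \eqref{eq:chi1}, \eqref{eq:chi2} and \eqref{eq:P}, the functions $g_\pm(\cdot+\nu_\pm)$ satisfy the hypotheses of Lemma~\ref{lem:half} up to a factor
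\[
C_*(CL\eps^{-7})^n\leq C_*e^{2nT_1}.
\]
Let $w_\pm$ be the corresponding solutions. For $x\in W-Re_1$, define
\[
w(\tau,x)=\sum_\pm w_\pm(\tau,x+R'e_1-2\nu_\pm).
\]
Here $(x+R'e_1-2\nu_\pm)\cdot\nu_\pm\geq1$. As $\tau\to0$, $w$ and its derivatives tend to $P$ and its derivatives. Moreover $e^{-2nT_1}w$ satisfies \eqref{eq:half} with $\delta/4$ in place of $\delta/3$. Finally, the function
\[
v(t,x)=e^{dt-|x|^2/2}\,w\Big(\frac{e^{4t}-1}4,e^{2t}x\Big)
\]
solves $(\partial_t-H)v=0$. It satisfies \eqref{eq:v} because $2N-d-12\geq10$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:pos}}

Fix $T>T_1>1$. For $f(t)=e^{-tH}f_0$, let
\[
\cN(f)=\|f\|_{L^2((0,T)\times\omega)}+\|f(T)\|.
\]
We first show that
\begin{equation}\label{eq:weak}
\|f(T_2)\|\leq C_*\cN(f)\qquad\text{for some }T_2<T\text{ independent of }f.
\end{equation}
Let $E_n$ be the orthogonal projection on $\ker(H-2n-d)$.

\medskip\noindent\textit{First step: duality.}
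Let $\Phi\in\ker(H-2n-d)$ and $A>0$. Suppose that $(\partial_t-H)V=F$ on $(0,\infty)\times\R^d$, and that:
\begin{itemize}
\item in $L^2(\R^d)$, $V(t)\to V_0$ as $t\to0$ and $V(t)\to0$ as $t\to\infty$;
\item $V_0=\Phi$ outside $\omega$, and $\|\Phi-V_0\|\leq A$;
\item $F(t)=0$ outside $\omega$ for $t\leq T$, and $\|F(t)\|\leq Ae^{-t}$ for all $t$.
\end{itemize}
For $0<s<1$ we have $\langle V_0,f(s)\rangle=-\int_0^\infty\langle F(t),f(t+s)\rangle\dd t$. Splitting the integral at $t=T-s$, we obtain
\[
e^{-(2n+d)s}|\langle\Phi,f_0\rangle|\leq A\cN(f)+A\|f(s)\|_{L^2(\omega)}.
\]
Integration in $s$ gives
\begin{equation}\label{eq:mode}
|\langle\Phi,f_0\rangle|\leq C(n+1)A\,\cN(f).
\end{equation}

\medskip\noindent\textit{Second step: case} (ii).
We may assume that $\R^d\setminus\omega\subset W-R_0e_1$ with $R_0>0$. Let $R=e^{2T}R_0+1$. Choose a smooth function $\theta$ with bounded derivatives, supported in $W-Re_1$ and equal to $1$ on $W-(R-1)e_1$. With $\varphi$ and $v$ as in Proposition~\ref{prop:wedge}, the first step applies to $\Phi=\varphi$ and $V=\theta(e^{2t}x)v$, with $A=C_*e^{2nT_1}$. Thus $\|E_nf_0\|\leq C_*(n+1)e^{2nT_1}\cN(f)$. Summing over $n$ yields \eqref{eq:weak} for any $T_2\in(T_1,T)$.

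\medskip\noindent\textit{Third step: case} (i).
In a compact metric space, each component has arbitrarily small neighborhoods that are both open and closed. So $\Sph^{d-1}\setminus\Omega$ is a finite disjoint union of compact sets $K_j$, each contained in a wedge $W^j$ of half-aperture $\alpha$. Choose functions $\theta_j\in C^\infty(\Sph^{d-1})$ with disjoint supports, with $\theta_j$ supported in $W^j$ and equal to $1$ near $K_j$. Extend them as homogeneous functions of degree $0$.

These cutoffs are singular at the vertex. To compensate, we use the operator
\[
Q=\Delta_\Sph(\Delta_\Sph+d-1),\qquad\Delta_\Sph=\sum_{k<l}(x_k\partial_l-x_l\partial_k)^2.
\]
It is symmetric, commutes with $H$ and annihilates affine functions. Let $v_j$ be given by Proposition~\ref{prop:wedge} for the wedge $W^j$, with $R=1$. By Taylor's formula at $x=0$ and \eqref{eq:v},
\[
|\partial_x^\mu Qv_j|\leq C_*e^{2nT_1}|x|^{2-|\mu|}e^{-10t-\delta|x|^2/20}\qquad(x\in W^j,\ |\mu|\leq2).
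\]
Therefore $V=\sum_j\theta_jQv_j$ has bounded second derivatives in $x$, and
\[
F=(\partial_t-H)V=\sum_j\big(2\nabla\theta_j\cdot\nabla Qv_j+(\Delta\theta_j)Qv_j\big)
\]
vanishes outside $\omega$. The first step applies with $\Phi=Q\varphi$ and $A=C_*e^{2nT_1}$. It gives
\[
\|QE_nf_0\|\leq C_*(n+1)e^{2nT_1}\cN(f).
\]

Write $f=f'+f''$, where $f'$ is the projection on the spherical harmonics of degree at most $1$. On higher degrees $Q\geq1$. So, if $T_1<T_0<T_2<T$, then $\|f''(t)\|\leq C_*\cN(f)$ for $t\geq T_0$. On the finite-dimensional space of harmonics of degree at most $1$, the norms of $L^2(\Omega)$ and $L^2(\Sph^{d-1})$ are equivalent. Hence
\[
\|f'(t)\|\leq C_*\|f'(t)\|_{L^2(\omega)}\leq C_*\|f(t)\|_{L^2(\omega)}+C_*\cN(f)\qquad(t\geq T_0).
\]
Since $\|f(t)\|$ is non-increasing, integration over $(T_0,T_2)$ proves \eqref{eq:weak}.

\medskip\noindent\textit{Fourth step: compactness and uniqueness.}
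If \eqref{eq:obs} fails, there are solutions $f_k$ with $\|f_k(T)\|=1$ and $\|f_k\|_{L^2((0,T)\times\omega)}\to0$. By \eqref{eq:weak}, a subsequence of $f_k(T_2)$ converges weakly to some $f_*$. The operator $e^{-tH}$ is compact for $t>0$. Thus $\|e^{-(T-T_2)H}f_*\|=1$, and $e^{-tH}f_*$ vanishes on $\omega$ for $0<t<T-T_2$. As $e^{-tH}f_*$ is real-analytic, it vanishes everywhere, which is a contradiction.\qed

\section{Proof of the negative result}\label{sec:neg}

\subsection{Proof of Theorem~\ref{th:neg}(i)}

This is the classical test of observability on the heat kernel. It is enough to prove that $\tanh2T\geq\sin2\alpha$ when $\alpha\leq\pi/4$. With $\tau=\tanh2t$, the kernel of $e^{-tH}$ is
\[
K_t(x,y)=(2\pi\sinh2t)^{-d/2}\exp\Big(-\frac{|x-\sqrt{1-\tau^2}\,y|^2}{2\tau}-\frac{\tau|y|^2}2\Big).
\]
Take $y$ on the axis of the round cone. For $x\in\omega$,
\[
\frac{|x-\sqrt{1-\tau^2}\,y|^2}{\tau}+\tau|y|^2\geq\Big(\frac{\sin^2\alpha}\tau+\tau\cos^2\alpha\Big)|y|^2\geq|y|^2\sin2\alpha.
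\]
For $\eta\in(0,1)$, inequality \eqref{eq:obs} applied to $f(t)=K_{t+\eta}(\cdot,y)$ gives
\[
e^{-|y|^2\tanh2(T+\eta)}\leq C_\eta e^{-(1-\eta)|y|^2\sin2\alpha}.
\]
Let $|y|\to\infty$, then $\eta\to0$.\qed

\subsection{Proof of Theorem~\ref{th:neg}(ii)}

We may assume that $\omega\cap W_\alpha=\emptyset$. We start with the estimate on polynomials. The cones $\cK_\pm$ are defined in \eqref{eq:K}.

\begin{lemma}\label{lem:split}
There is $C_*>0$ such that every polynomial $P$ of degree at most $n$ is a sum $g_++g_-$ of entire functions with
\[
|g_\pm|\leq A\ \text{ on }\cK_\pm,\qquad|g_\pm|\leq Ae^{|\zeta|^2}\ \text{ on }\C^d,
\]
where $A=C_*e^{2n(T+1)}\|Pe^{-|x|^2/2}\|$.
\end{lemma}

\begin{proof}
The function $Pe^{-|x|^2/2}$ is a combination of eigenfunctions with eigenvalues at most $2n+d$. Steer $f_0=-e^{(T+1)H}(Pe^{-|x|^2/2})$ to zero with a control $u$ of norm at most $C_*\|f_0\|$, and apply $e^{-H}$ to Duhamel's formula. Partition $\omega$ into two sets $\omega_\pm\subset\{x\cdot\nu_\pm\leq0\}$. We get $P=g_++g_-$, with
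\[
g_\pm(\zeta)=\int_0^T\!\!\int_{\omega_\pm}M_{T+1-t}(x,\zeta)u(t,x)\dd x\dd t.
\]
The bound on $\C^d$ follows from \eqref{eq:Mbound}.

Let $\zeta\in\cK_\pm$, and let $\xi$ be the projection of $\Re\zeta$ on $\nu_\pm^\perp$. Then $\Re(\zeta^2)\geq2|\xi|^2$, and $x\cdot\Re\zeta\leq x\cdot\xi$ for $x\in\omega_\pm$. So the numerator in the exponent of \eqref{eq:mehler} has real part at least $|x-2q\xi|^2$. Hence $\|M_t(\cdot,\zeta)\|_{L^2(\omega_\pm)}\leq C$ for $t\geq1$, which gives the bound on $\cK_\pm$.
\end{proof}

We test this splitting on a thin complex curve with one side in $\cK_+$ and the other in $\cK_-$. Fix $\eta\in(0,1)$ and $B>0$, and let $\eps$ be small in terms of $\eta$ and $B$. Set $\eps'=(1+\eta)\eps$ and
\[
\mathcal R=\{\sigma+i\beta:|\sigma|\leq\eps',\ |\beta|\leq B\},\qquad\Lambda(\vartheta)=-\int_0^\vartheta\artanh(\tan s)\dd s.
\]
The function $\Lambda$ is even and holomorphic for $|\sigma|<\pi/4$. On $\mathcal R$,
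\begin{equation}\label{eq:Lambda}
\Lambda(\sigma+i\beta)=\Lambda(i\beta)-i\sigma a(\beta)+O(\eps^2),\qquad\Lambda(i\beta)=\int_0^\beta a\geq0.
\end{equation}
For a large even integer $n$, let $R=e^{2T+5}\sqrt n$ and
\[
r(\vartheta)=Re^{\Lambda(\vartheta)/\eps'},\qquad\zeta(\vartheta)=r(\vartheta)(\cos\vartheta,\sin\vartheta,0,\dots,0).
\]
By \eqref{eq:Lambda}, on $\mathcal R$ we have
\[
|r|\geq R/e,\qquad2|\zeta|^2\leq E:=C_BR^2e^{2\Lambda(iB)/\eps'}.
\]
On the side $\sigma=\eps'$, we have $\rho=-a+O(\eps)$. There, the right-hand side of \eqref{eq:polar} equals $1+\eta\eps\cos2a+O(\eps^2)$, which is at least $1$. So this side is mapped into $\cK_+$. Since $\Lambda$ is even, the side $\sigma=-\eps'$ is mapped into $\cK_-$.

Apply Lemma~\ref{lem:split} to $P=(\zeta_1^2+\zeta_2^2)^{n/2}$, for which $\|Pe^{-|x|^2/2}\|^2=\pi^{d/2}n!$. On the curve, $P=r^n$, and $A|r|^{-n}\leq e^{-n}$ for large $n$. The holomorphic functions $F_\pm=g_\pm(\zeta(\vartheta))\,r(\vartheta)^{-n}$ thus satisfy
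\[
F_++F_-=1,\qquad|F_\pm|\leq e^{-n}\text{ for }\sigma=\pm\eps',\qquad|F_+F_-|\leq e^{E-n}\text{ on }\mathcal R.
\]
In particular, $|F_+F_-|\leq2e^{-n}$ on both vertical sides. With $\lambda=\pi/(2\eps')-1$, the maximum principle gives
\[
\log|F_+F_-|\leq\log2-n+E\,\frac{\cos\lambda\sigma\,\cosh\lambda\beta}{\sin\eps'\,\cosh\lambda B}\qquad\text{on }\mathcal R.
\]
By continuity, $|F_+|=1/2$ at some point of the segment $\beta=0$, and $|F_+F_-|\geq1/4$ at that point. Therefore $n-\log8\leq2Ee^{-\lambda B}/\sin\eps'$. We divide by $n$ and let $n\to\infty$:
\[
e^{4T}\geq c_B\,\eps\exp\Big(\frac2{\eps'}\int_0^B\Big(\frac\pi4-a(\beta)\Big)\dd\beta\Big).
\]
Finally, $\int_0^\infty(\pi/4-a)\dd\beta=\int_0^\infty\arctan e^{-2\beta}\dd\beta=G/2$. As $\eta$ and $B$ are arbitrary, $4\eps T\geq G-o(1)$.\qed

\section{The minimal time for planar cones and round cones}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
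If $2\alpha\geq\pi/2$, then $\omega$ misses a sector of angle $\pi/2$, and Theorem~\ref{th:neg}(i) gives $T^*(\omega)=+\infty$. Otherwise, let $\eps=\pi/4-\alpha$. Each component of $\Sph^1\setminus\Omega$ lies in an open sector of half-aperture $\alpha+\eps^2<\pi/4$. Theorem~\ref{th:pos}(i) gives finiteness and the upper bound. Theorem~\ref{th:neg}(ii) gives the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:round}]
The set $\omega$ misses a round cone of half-aperture $\alpha=\pi-\phi$. By Theorem~\ref{th:neg}(i), $T^*(\omega)$ is positive, and it is infinite if $\alpha\geq\pi/4$. If $\alpha<\pi/4$, the complement of $\omega$ is the union of a ball and the closure of that cone. It lies in a translate of $-W_\alpha$, so Theorem~\ref{th:pos}(ii) applies.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:half}}\label{app:half}

We drop the sign, rotate $\nu$ to $e_1$ and write $x=(x_1,x')$. We may assume $\delta<1/40$. Let $\tilde g=g(\cdot+e_1)$. By Cauchy's estimates, for $|\mu|\leq6$,
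\begin{equation}\label{eq:A1}
|\partial^\mu\tilde g|\leq C(1+|\zeta|)^{-N}\ \text{ on }\cS,\qquad|\partial^\mu\tilde g|\leq Ce^{2\delta^3|\zeta|^2}\ \text{ on }\cD.
\end{equation}
On $\cD\setminus\cS$ we have
\[
|\zeta|^2\leq2(\Re\zeta_1)^2+|\Re\zeta'|^2\leq(1-\delta)|\zeta|^2+|\Re\zeta'|^2,
\]
that is, $\delta|\zeta|^2\leq|\Re\zeta'|^2$. Consequently,
\begin{equation}\label{eq:A2}
|\partial^\mu\tilde g|\leq Ce^{2\delta^2|\Re\zeta'|^2}\quad\text{on }\cD.
\end{equation}

For $b>0$ and $\xi\in\R^{d-1}$, let $\Sigma_{b,\xi}\subset\cD$ be the contour
\[
\zeta=\big(\sqrt{b^2+|y|^2},\xi\big)+iy,\qquad y\in\R^d.
\]
On it, $\mathrm d\zeta_1\wedge\dots\wedge\mathrm d\zeta_d=i^d\big(1-iy_1/\sqrt{b^2+|y|^2}\big)\dd y$, and
\begin{equation}\label{eq:A3}
\Re\big((\zeta-x)^2\big)=|\xi-x'|^2+(b-x_1)^2-2x_1\big(\sqrt{b^2+|y|^2}-b\big).
\end{equation}
For $\tau>0$ and $x_1>0$, define
\[
w(\tau,x)=\frac1{i^d(4\pi\tau)^{d/2}}\int_{\Sigma_{b,\xi}}e^{(\zeta-x)^2/(4\tau)}\tilde g(\zeta)\dd\zeta_1\wedge\dots\wedge\mathrm d\zeta_d.
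\]
By \eqref{eq:A2} and \eqref{eq:A3}, the integrand decays exponentially in $y$, locally uniformly in $(\tau,x,b,\xi)$. By Stokes' theorem, $w$ does not depend on $(b,\xi)$, and $\partial_x^\mu w$ is given by the same integral with $\partial^\mu\tilde g$ in place of $\tilde g$. Differentiating under the integral shows that $(\partial_\tau+\Delta)w=0$. From now on, $x_1\geq1$.

\medskip\noindent\textit{First case: $\tau\leq2/\delta$.}
Take $b=x_1$, $\xi=x'$, and substitute $y=\sqrt\tau z$. By \eqref{eq:A3},
\[
\frac{\Re((\zeta-x)^2)}{4\tau}\leq-\frac{|z|^2}{2(2+\sqrt\tau|z|)}.
\]
Together with \eqref{eq:A2}, this gives $|\partial_x^\mu w|\leq C_*e^{2\delta^2|x|^2}$. Since $4\delta^2(1+8/\delta)\leq1-\delta/3$, we obtain \eqref{eq:half}. As $\tau\to0$ with $z$ fixed, $\zeta\to x$ and $(\zeta-x)^2/\tau\to-|z|^2$. By dominated convergence, $\partial_x^\mu w(\tau,x)\to\partial^\mu\tilde g(x)$.

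\medskip\noindent\textit{Second case: $\tau\geq2/\delta$.}
Take $\xi=x'/2$ and $b=x_1+(1-\delta)|\xi|+\sqrt\tau$. Since $b>(1-\delta)|\xi|$, the contour lies in $\cS$. Moreover $|\zeta|^2\geq\tau+|y|^2$ on it. By \eqref{eq:A3} and convexity,
\[
\Re\big((\zeta-x)^2\big)\leq|\xi|^2+\big((1-\delta)|\xi|+\sqrt\tau\big)^2\leq(2-\delta)|\xi|^2+\tau/\delta.
\]
So \eqref{eq:A1} gives
\[
|\partial_x^\mu w|\leq C_*\tau^{-N/2}\exp\frac{(1-\delta/2)|x|^2}{8\tau}.
\]
This implies \eqref{eq:half}, because $(1-\delta/2)(1+1/(4\tau))\leq1-\delta/3$.\qed

\section{Construction of the holomorphic cutoff (Lemma~\ref{lem:cutoff})}\label{app:cutoff}

Here $d=2$. Polar coordinates map $\{r\neq0,\ |\rho|<\pi/4\}\times\{|\sigma|<7\pi/8\}$ biholomorphically onto an open set $\cU\subset\C^2$, which is therefore pseudoconvex.

This set contains $\cD_\pm$. Indeed, on $\cD_+$ we have $\Re(\zeta^2)>0$, so we can choose $|\rho|<\pi/4$. With $\gamma=\pi/4+\eps$, the two numbers $e^{\mp i\gamma}(\zeta_1\pm i\zeta_2)=re^{\pm i(\vartheta-\gamma)}$ have positive real part, so we can choose $|\sigma-\gamma|<\pi/2$. The case of $\cD_-$ is symmetric.

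We will correct a smooth cutoff by solving a $\bar\partial$ equation with the following weight. Define $\kappa\in(1,2)$ by $\pi/(2\kappa)=\pi/4+\eps/2$.

\begin{lemma}\label{lem:weight}
On $\cS_\pm$ we have $\pm\sigma\geq\eps-2\eps^2$. Moreover, there is a continuous plurisubharmonic function $\psi$ on $\cU$ such that
\[
0\leq\psi\leq C|\zeta|^\kappa,\qquad\psi=0\ \text{ on }\cS_+\cup\cS_-,\qquad\psi\geq(|\zeta|/L)^\kappa\ \text{ if }|\sigma|\leq\eps^3.
\]
\end{lemma}

\begin{proof}
\textit{First step: a holomorphic phase.}
Let $m=\pi/4+a=\arctan e^{2\beta}$ and $p=\min(1,e^\beta)$, so that $cp^2\leq m\leq Cp^2$. For $|\sigma|<\pi/4$, or for $\beta<0$, set
\[
h(\vartheta)=-\frac12\int_0^{e^{-2i\vartheta}}\frac{\arctan s}s\dd s,\qquad k(\vartheta)=(1+\eta)h(\vartheta)-\eta\log(1+e^{-i\vartheta}).
\]
These functions are holomorphic, $h'=i\arctan e^{-2i\vartheta}$, and $k(-\bar\vartheta)=\overline{k(\vartheta)}$. The function $\beta\mapsto k(i\beta)$ is negative and decreasing, with
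\begin{equation}\label{eq:k0}
k(0)=-(1+\eta)G/2-\eta\log2>-G/2-3\eta/2.
\end{equation}
For $B\geq1$, let
\[
\Pi=\{|\sigma|<\pi/8\}\cup\{|\sigma|<7\pi/8,\ \beta<-B\}.
\]
On $\overline\Pi$ we have $|h'|+|h''|\leq Cm$ and $|k'|\leq Cp$, with constants independent of $B$.

Suppose $\sigma\geq0$. The logarithmic term of $k$ has imaginary part $\eta\arg(1+e^{\beta+i\sigma})\geq c\sigma p$. Also,
\[
\Im h(\vartheta)=\int_0^\sigma\Re\arctan e^{2\beta-2is}\dd s=\sigma m\,(1+O(\sigma)).
\]
This quantity is non-negative for $\sigma\leq\pi/8$, and it is $O(e^{-B}\sigma p)$ for $\beta\leq-B$. We can thus fix $B$, depending only on $\eta$, so that
\begin{equation}\label{eq:Imk}
\Im k\geq c\sigma p\quad\text{and}\quad\Im k\geq(1+\eta)(1-C\sigma)\sigma m\qquad\text{on }\overline\Pi\cap\{\sigma\geq0\}.
\end{equation}

\medskip\noindent\textit{Second step: the weight.}
Define
\[
\ell=\log r+i\vartheta+k(\vartheta)/\eps,\qquad\mathcal O=\{\zeta\in\cU:\vartheta\in\Pi,\ |\Im\ell|<\pi/(2\kappa)\}.
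\]
Let $\psi_1=\Re e^{\kappa\ell}$ on $\mathcal O$, and $\psi_1=0$ on $\cU\setminus\mathcal O$. At a point of $\cU$ with $\vartheta\in\partial\Pi$, we have $|\sigma|\geq\pi/8$ and $\beta\geq-B$, so $|\Im\ell|>\pi$ by \eqref{eq:Imk}. Hence $|\Im\ell|=\pi/(2\kappa)$ on $\cU\cap\partial\mathcal O$, and $\psi_1$ is continuous. It is non-negative, and pluriharmonic where it is positive, so it is plurisubharmonic. We set
\[
\psi(r,\vartheta)=\psi_1(r,\vartheta)+\psi_1(r,-\vartheta).
\]

On $\mathcal O$ we have $|\Im k|\leq C\eps$, so $|\sigma|p\leq C\eps$ by \eqref{eq:Imk}. Then $\Re k\leq k(i\beta)+C|\sigma|p\leq C\eps$, and $|e^\ell|\leq C|r|e^{-\beta}\leq C|\zeta|$. This is the upper bound.

If $|\sigma|\leq\eps^3$ and $\beta\leq0$, then $|k(\vartheta)-k(i\beta)|\leq C\eps^3$ and $|r|e^{-\beta}\geq|\zeta|$. So $|\Im\ell|\leq\pi/4+C\eps^2$ and $|e^\ell|\geq c|\zeta|e^{k(0)/\eps}$. By \eqref{eq:k0},
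\[
\psi_1\geq c\eps\big(|\zeta|e^{k(0)/\eps}\big)^\kappa\geq(|\zeta|/L)^\kappa.
\]
For $\beta\geq0$, the second term of $\psi$ gives the same lower bound.

\medskip\noindent\textit{Third step: the weight vanishes on $\cS_\pm$.}
The maps $(r,\vartheta)\mapsto(r,-\vartheta)$ and $(r,\vartheta)\mapsto(\bar r,-\bar\vartheta)$ both exchange $\cS_+$ and $\cS_-$, and the second one preserves $\psi_1$. So it is enough to treat $\psi_1$ on $\cS_+$.

Let $\zeta\in\cS_+$, $s=\sigma-\eps$ and $\xi=\rho+a$. By \eqref{eq:polar},
\begin{equation}\label{eq:B1}
\cos\xi\cos s+\cos(\rho-a)\sin s>1-\eps^4.
\end{equation}
Both $\cos\xi$ and $\cos(\rho-a)$ are positive. If $s<0$, this forces $\cos s>1-\eps^4$. Hence $\sigma\geq\eps-2\eps^2$ in all cases, and in particular $|s|\leq\sigma$.

Next, $\cos(\rho-a)=\sin(2m-\xi)$ differs from $-\sin\xi$ by at most $2m$. So \eqref{eq:B1} gives $1-\cos(\xi+s)\leq\eps^4+2m\sigma$. Since $|\xi+s|<3\pi/2$, it follows that $|\xi+s|\leq C(\eps^2+\sqrt{m\sigma})$. We may assume that $\vartheta\in\Pi$. With $J=\Im k/\eps$, we get
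\begin{equation}\label{eq:B2}
\Im\ell=\frac\pi4+\eps+(\xi+s)-m+J\geq\frac\pi4+\frac\eps2+J-m-C\sqrt{m\sigma}.
\end{equation}
As $\sigma\geq\eps/2$, the first inequality of \eqref{eq:Imk} shows that $\sqrt{m\sigma}\leq C\sqrt\eps\,J$. We also have $m\leq J/(1+\eta/2)$. This follows from the first inequality of \eqref{eq:Imk} if $\sigma\geq\sqrt\eps$, and from the second one if $\eps-2\eps^2\leq\sigma\leq\sqrt\eps$. So \eqref{eq:B2} yields $\Im\ell\geq\pi/(2\kappa)$, and $\psi_1(\zeta)=0$.
\end{proof}

We use H\"ormander's theorem \cite[Theorem 4.4.2]{hormander} in the following form.

\begin{prop}[H\"ormander]
Let $\cU\subset\C^2$ be open and pseudoconvex, and let $\Psi$ be plurisubharmonic on $\cU$. For every $\bar\partial$-closed $(0,1)$-form $Y$ with $\int_\cU|Y|^2e^{-2\Psi}<\infty$, there is a function $U$ such that $\bar\partial U=Y$ and
\[
\int_\cU|U|^2e^{-2\Psi}(1+|\zeta|^2)^{-2}\leq\int_\cU|Y|^2e^{-2\Psi}.
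\]
\end{prop}

\begin{proof}[Proof of Lemma~\ref{lem:cutoff}]
On $\cU$, the function $\sqrt r\cos(\vartheta/2)$ has modulus comparable to $|\zeta|^{1/2}$ and argument in $[-9\pi/16,9\pi/16]$. So the holomorphic function $j(\zeta)=(1+\sqrt r\cos(\vartheta/2))^2$ has modulus comparable to $1+|\zeta|$. Set
\[
\hat\zeta=\eps^7\zeta/\sqrt n,\qquad F(\zeta)=\zeta^2j(\hat\zeta)^n,\qquad\Psi(\zeta)=n\psi(\hat\zeta).
\]
The function $F$ has no zero on $\cU$, and
\begin{equation}\label{eq:B3}
\Psi\leq Cn+C\eps^{14}|\zeta|^2,\qquad|F|\leq C^n|\zeta|^2e^{\eps^{14}|\zeta|^2}.
\end{equation}
On $\nu_\pm+\cD_\pm$ we have $\Re(\zeta^2)\geq1$, hence
\begin{equation}\label{eq:B4}
|F|\geq c^n(1+|\hat\zeta|)^n\quad\text{on }\nu_\pm+\cD_\pm.
\end{equation}

Let $\theta$ be a smooth function of $\sigma$ with values in $[0,1]$, equal to $1$ for $\sigma\leq-\eps^3$ and to $0$ for $\sigma\geq\eps^3$. Since $\mathrm d\vartheta=(\zeta_1\mathrm d\zeta_2-\zeta_2\mathrm d\zeta_1)/\zeta^2$, we have $|\zeta^2\,\bar\partial\theta|\leq C_*|\zeta|$. By Lemma~\ref{lem:weight}, on the support of $\bar\partial\theta$,
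\[
(1+|\hat\zeta|)e^{-\psi(\hat\zeta)}\leq CLe^{-|\hat\zeta|/(2L)}.
\]
The form $Y=F\bar\partial\theta$ therefore satisfies $\int_\cU|Y|^2e^{-2\Psi}\leq C_*n^3(CL)^{2n}$. Let $U$ be given by H\"ormander's theorem, and define
\[
\chi_+=\theta-U/F,\qquad\chi_-=1-\chi_+.
\]
These functions are holomorphic on $\cU$.

If $\zeta\in\nu_\pm+\cS_\pm$, the ball of center $\zeta$ and radius $1/10$ lies in $\cS_\pm$. On this ball $\Psi=0$ and $F\chi_\pm=\mp U$. The mean value inequality gives
\[
|F\chi_\pm(\zeta)|\leq C_*(CL)^n(1+|\zeta|)^2,
\]
and \eqref{eq:chi1} follows from \eqref{eq:B4}. If $\zeta\in\nu_\pm+\cD_\pm$, the same ball lies in $\cU$, where $|F\chi_\pm|\leq|F|+|U|$. The mean value inequality, \eqref{eq:B3} and \eqref{eq:B4} then give \eqref{eq:chi2}.
\end{proof}

\end{document}
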